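\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Shapes of least Stokes drag\\ among irregular domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Pironneau's minimal drag problem in the plane. Among all bounded measurable sets of given area, the Stokes drag is minimized by the lens with two corners which Richardson derived from the first order optimality condition, and by no other set. Neither regularity nor connectedness is assumed. The main tool is a weighted area theorem for arbitrary compact sets, obtained from the Ahlfors function and Schur's inequality for matrices. In dimension three, we prove that there is an optimal body of revolution with a symmetric, monotone profile.

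{\it Keywords:\,} Shape optimization, shape derivatives, Stokes drag, isoperimetric inequality, Ahlfors function
\end{abstract}

\section{Introduction and main results}

This paper determines {\em the plane obstacle of given area which has the least drag in a slow viscous flow}. All bounded measurable sets are allowed to compete.

We write $z=x+iy$ and $r=|z|$. Let $E\subset\R^2$ be bounded and measurable, with area $|E|>0$. The Stokes flow which exerts on $E$ a normalized force along the $x$-axis has a stream function $\psi_E\in H^2_{loc}(\R^2)$. It satisfies $\nabla\psi_E=0$ a.e. on $E$,
\begin{equation}\label{stokes}
\int_{\R^2}\Delta\psi_E\,\Delta\eta=0\quad\text{for all compactly supported $\eta\in H^2$ with $\nabla\eta=0$ a.e. on $E$,}
\end{equation}
and, for some $\rho>0$ and $a\in\R$,
\begin{equation}\label{exp}
\psi_E=y\Big(\log\frac r\rho-\frac12\Big)+ax+O(\log r)\quad\text{as }r\to\infty
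\end{equation}
(see the Appendix). The number $\rho=\rho(E)$ is the {\em equivalent radius} of $E$. For a disk it is the radius. In the limit of small Reynolds numbers, a cylinder of section $E$ has the drag of the circular cylinder of radius $\rho(E)$, see \cite{Ri}. Minimizing the drag therefore means minimizing $\rho$.

The classical approach goes through the shape derivative, computed by Pironneau \cite{Pi} in space and by Richardson \cite{Ri} in the plane. If $E$ is regular, with outer normal $\nu_E$, then
\begin{equation}\label{had}
\frac{d}{dt}_{|t=0}\log\rho\big((Id+t\xi)(E)\big)=\frac1{4\pi}\int_{\partial E}|\Delta\psi_E|^2\,\xi\cdot\nu_E .
\end{equation}
So the vorticity $\Delta\psi_E$ should have constant modulus on the boundary of an optimal shape. But it changes sign, by (\ref{exp}), and a connected optimal shape cannot be regular. Richardson solved the optimality condition with two jumps of sign, and found a lens with two corners of about $102.5^\circ$. With
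$$d(t)=t\cosh t-\sinh t,\qquad n(t)=1-(1+t)e^{-t},$$
this lens is, up to scale, the compact set $K_*$ bounded by the two arcs $p\in\R\mapsto(x_*(p),\pm y_*(p))$, where
\begin{equation}\label{profile}
x_*(p)=\frac8\pi\int_0^\infty\frac{\tau\sinh\tau}{d(2\tau)}\sin\tau p\,d\tau,\qquad
y_*(p)=\frac8\pi\int_0^\infty\frac{d(\tau)}{d(2\tau)}\cos\tau p\,d\tau .
\end{equation}

This leaves the main question open: {\em is $K_*$ really a minimizer?}

A first order condition answers it only if one knows beforehand that a minimizer exists, is connected and is piecewise smooth. Lamboley and Pierre \cite{LP} described what survives of formulas like (\ref{had}) around irregular sets. Around a set of finite perimeter, a shape derivative is still a linear form in $\xi\cdot\nu_E$, but a single cusp can prevent this form from being bounded for the uniform norm, even when it is positive. On the side of existence, \v Sver\'ak's theory \cite{Sv} applies in a container, with a bound on the number of components. On the side of regularity, Lamboley and Nahon \cite{LN} described the free boundary of a closely related fourth order problem away from points of density one; they quote the optimality of Richardson's profile as a conjecture. De Philippis, Hirsch and Nahon \cite{DHN} proved that the velocity is Lipschitz for local minimizers of the Stokes free boundary problem.

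Our main result gives a complete answer, without using any regularity theory for the free boundary.

\begin{theorem}\label{main}
Every bounded measurable set $E\subset\R^2$ of positive area satisfies
$$\rho(E)\ge\kappa\sqrt{\frac{|E|}{\pi}},\qquad\text{where}\quad
\kappa=\frac{e^{(1-J)/2}}{\sqrt2}\approx0.8888,\quad J=\int_0^\infty\frac{n(t)^2}{t\,d(t)}\,dt .$$
Equality holds if and only if $E=c+\gamma K_*$ a.e., for some $c\in\C$ and $\gamma>0$.
\end{theorem}

The idea is to impose the optimality condition on a {\em test} vorticity. Let $\D$ be the unit disk and
$$H(w)=\frac4\pi\im\artanh w\qquad(w\in\D).$$
This harmonic function equals $1$ on the upper half circle and $-1$ on the lower one. For a connected obstacle, one may carry $H$ to the fluid by the Riemann map, in the manner of P\'olya and Szeg\H o \cite{PS}. This raises a second question: {\em what replaces the Riemann map for an obstacle of arbitrary topology?}

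Call {\em exterior domain} a connected open set $\Omega\subset\C$ whose complement $\Omega^c$ is compact and has positive area. Call {\em admissible} a holomorphic map $\varphi:\Omega\to\D$ such that $\varphi(z)=\gamma/z+O(z^{-2})$ at infinity, with $\gamma>0$. We set
$$\M(\Omega,\varphi)=\lim_{R\to\infty}\Big[\frac1{\gamma^2}\Big(|\Omega^c|+\int_{\Omega\cap B_R}H(\varphi)^2\Big)-\frac{16}\pi\log\frac R\gamma\Big].$$
Let $\M_*$ be its value for $\Omega_*=\C\setminus K_*$ and the admissible Riemann map $\varphi_*$ of $\Omega_*$.

\begin{theorem}\label{area}
Every exterior domain $\Omega$ carries an admissible map $\varphi$ such that $\M(\Omega,\varphi)\le\M_*$, and such that, in case of equality, $\Omega^c$ contains a translate of $\gamma K_*$.
\end{theorem}

\begin{remark}
If $H$ is replaced by $0$, the analogous statement is the inequality $|\Omega^c|\le\pi\gamma^2$ of Ahlfors and Beurling \cite{AB}. Our proof represents multiplication by $z$ on a Hardy space by a matrix function on $\D$. Models of this kind are familiar in operator theory \cite{AD}, and operator inequalities were applied to isoperimetric problems in \cite{Kh}. Here the point is that Schur's inequality has the right sign against the subharmonic weight $H^2$.
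\end{remark}

The same test vorticity is useful for Pironneau's original problem. For a compact set $K\subset\R^3$, the drag is
$$\mathcal D(K)=\inf\Big\{\int_{\R^3}|\nabla v|^2;\ v\in C_c^\infty(\R^3,\R^3),\ \nabla\cdot v=0,\ v=(0,0,1)\text{ near }K\Big\}.$$
We use cylindrical coordinates $r=(x_1^2+x_2^2)^{1/2}$, $t=x_3$. By a {\em body of revolution} we mean a compact set, invariant under rotations about the $t$-axis, such that the union of this axis and of its section in the half plane $\{r\ge0\}$ is connected. This excludes rings.

\begin{theorem}\label{space}
Among bodies of revolution of given volume, $\mathcal D$ has a minimizer of the form $\{|t|\le\ell,\ r\le R(t)\}$, with $R$ even and nonincreasing on $[0,\ell]$. The modulus of the vorticity of its flow is bounded, and tends to its supremum at each boundary point with $r\ne0$ and $t\ne0$.
\end{theorem}

This is less complete than Theorem \ref{main}. We do not prove uniqueness, nor the conical ends predicted in \cite{Pi,Bo}, nor optimality among bodies without symmetry.

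Section \ref{s2} deduces Theorem \ref{main} from Theorem \ref{area}, which is proved in Section \ref{s3}. Section \ref{s4} treats dimension three. The explicit computations on $K_*$ are in the Appendix.

\section{Proof of the planar inequality}\label{s2}

To an admissible map $\varphi$ we associate the test vorticity
$$h_\varphi=-\frac\pi{2\gamma}H(\varphi)\ \text{ in }\Omega,\qquad h_\varphi=0\ \text{ in }\Omega^c .$$
Like $\Delta\psi_E$, it is harmonic near infinity and equals $2y/r^2+O(r^{-2})$ there. We need three properties of the lens, which are checked in the Appendix.

\begin{proposition}\label{lens}
\begin{itemize}
\item[(i)] $K_*$ is bounded by a Jordan curve, $|K_*|=8/\pi$, and $f_*:=\varphi_*^{-1}$ satisfies $f_*(w)=1/w+O(w)$.
\item[(ii)] The function $(1-H^2)f_*'+w^{-2}$ belongs to $L^2(\D)$ and is orthogonal to all holomorphic functions of $L^2(\D)$.
\item[(iii)] There exists $\psi_*\in H^2_{loc}\cap C^1$ with $\nabla\psi_*=0$ on $K_*$ and $\Delta\psi_*=h_{\varphi_*}$, which has an expansion (\ref{exp}) with $\rho=\rho_*:=\frac2\pi e^{(1-J)/2}$.
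\end{itemize}
\end{proposition}

\begin{lemma}\label{pair}
Let $\psi\in H^2_{loc}(\R^2)$ be biharmonic near infinity, with an expansion (\ref{exp}). Then
$$\int_{B_R}h\,\Delta\psi=4\pi\log\frac R\rho+o(1)\quad\text{as }R\to\infty$$
in each of the following cases:
\begin{itemize}
\item[(a)] $h=\Delta\psi_E$, and $\nabla\psi=0$ a.e. on $E$;
\item[(b)] $h=h_\varphi$, and $\nabla\psi=0$ quasi-everywhere on $\partial\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty$ be equal to $1$ on a large disk. By Green's formula and (\ref{exp}), which can be differentiated,
$$\int_{B_R}h\,\Delta\big((1-\chi)\psi\big)=\int_{\partial B_R}(h\,\partial_r\psi-\psi\,\partial_rh)=4\pi\log\frac R\rho+o(1).$$
It remains to see that $\int h\,\Delta(\chi\psi)=0$. In case (a), this is (\ref{stokes}). In case (b), the restriction of $P=\partial_z(\chi\psi)$ to $\Omega$ belongs to $H^1_0(\Omega)$, see \cite[Ch.~3]{HP}. Hence $\int_\Omega g\,\partial_{\bar z}P=0$ for every bounded holomorphic $g$. Since $4\partial_{\bar z}P=\Delta(\chi\psi)$ is real, we get $\int_\Omega\re g\;\Delta(\chi\psi)=0$. We take $\re g=H(t\varphi)$ with $t<1$, and let $t\to1$.
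\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}

\smallskip
\textbf{Step 1: an identity.} Let $K$ be a compact set of positive area on which a quasi-continuous representative of $\nabla\psi_E$ vanishes. Let $\Omega$ be the unbounded component of $\C\setminus K$, let $\varphi$ be given by Theorem \ref{area}, and put $\sigma=\pi|\Omega^c|/(8\gamma^2)$. By the definition of $\M$,
$$\int_{B_R}h_\varphi^2=\frac{\pi^2}4\M(\Omega,\varphi)-2\pi\sigma+4\pi\log\frac R\gamma+o(1).$$
We expand $\int_{B_R}(\Delta\psi_E-h_\varphi)^2$ and use both cases of Lemma \ref{pair}. This gives
$$\|\Delta\psi_E-h_\varphi\|_{L^2}^2=4\pi\log\frac{\rho(E)}\gamma+\frac{\pi^2}4\M(\Omega,\varphi)-2\pi\sigma .$$
For $(\Omega_*,\varphi_*)$ we have $\gamma=\sigma=1$, and case (b) applied to $\psi_*$ gives $0=4\pi\log\rho_*+\frac{\pi^2}4\M_*-2\pi$. By subtraction,
\begin{equation}\label{id}
2\pi\log\Big(\frac{\rho(E)^2}{|\Omega^c|}\,\frac{|K_*|}{\rho_*^2}\Big)
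=\|\Delta\psi_E-h_\varphi\|_{L^2}^2+2\pi(\sigma-1-\log\sigma)+\frac{\pi^2}4\big(\M_*-\M(\Omega,\varphi)\big).
\end{equation}
The three terms on the right are nonnegative.

\smallskip
\textbf{Step 2: the inequality.} We can choose such sets $K_j\subset E$ with $|K_j|\to|E|$. As $|\Omega_j^c|\ge|K_j|$, we obtain
$$\frac{\rho(E)^2}{|E|}\ge\frac{\rho_*^2}{|K_*|}=\frac{\kappa^2}\pi .$$
Moreover, Lemma \ref{pair} gives $\|\Delta\psi_{K_*}-\Delta\psi_*\|_{L^2}^2=4\pi\log(\rho_*/\rho(K_*))$. Thus $\rho(K_*)\le\rho_*$, and equality holds for $K_*$, its translates and its dilates.

\smallskip
\textbf{Step 3: uniqueness.} Assume that equality holds for $E$. Along the sets $K_j$, both sides of (\ref{id}) tend to $0$. Hence $\sigma_j\to1$, the numbers $\gamma_j$ stay away from $0$, and $h_{\varphi_j}-\Delta\psi_E\to0$ in $L^2$. Since $|h_{\varphi_j}|\le\pi/(2\gamma_j)$, the function $\Delta\psi_E$ is bounded, so that $\nabla\psi_E$ is continuous.

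The set $K=\{\nabla\psi_E=0\}$ is then closed. It is bounded by (\ref{exp}), and it contains $E$ a.e. For this $K$, the left side of (\ref{id}) is $2\pi\log(|E|/|\Omega^c|)\le0$. Therefore $E=\Omega^c$ a.e., $\sigma=1$ and $\M(\Omega,\varphi)=\M_*$. By Theorem \ref{area}, $\Omega^c$ contains some $c+\gamma K_*$, and $\sigma=1$ says that these two sets have the same area. \qed

\section{Using the Ahlfors function}\label{s3}

We prove Theorem \ref{area}. For matrices, $\|\cdot\|$ is the Hilbert--Schmidt norm.

\subsection{A matrix which replaces the Riemann map}

Assume first that $\partial\Omega$ consists of finitely many disjoint analytic Jordan curves. Let $\varphi$ be the Ahlfors function of $\Omega$, and let $m$ be its degree (see the Appendix). For $w\ne0$, the solutions of $\varphi(z)=w$ are denoted by $z_1(w),\dots,z_m(w)$. Let $\Pi$ be the $m\times m$ matrix ${\rm diag}(1,0,\dots,0)$.

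\begin{lemma}\label{model}
There is a matrix function $M(w)=\gamma\Pi/w+\widetilde M(w)$, with $\widetilde M$ holomorphic near $\overline\D$, whose eigenvalues are $z_1(w),\dots,z_m(w)$, and which is a normal matrix when $|w|=1$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hardy space of the holomorphic functions in $\Omega$ which vanish at infinity, with
$$\langle F,G\rangle=\frac1{2\pi\gamma}\int_{\partial\Omega}F\,\overline G\,|dz| .$$
Let $L$ be as in (\ref{gar}), and put $e_1=\varphi L$. Then $\overline{e_1}\,|dz|=L\,dz/i$, whence
\begin{equation}\label{rep}
\langle F,e_1\rangle=\frac1\gamma\lim_{z\to\infty}zF(z)\qquad(F\in\mathcal H).
\end{equation}
Multiplication by $\varphi$ is an isometry of $\mathcal H$ whose range has codimension $m$, and $\bigcap_k\varphi^k\mathcal H=\{0\}$. By (\ref{rep}), $e_1$ is a unit vector of $\mathcal N=(\varphi\mathcal H)^\perp$. We complete it to an orthonormal basis $e_1,\dots,e_m$ of $\mathcal N$. The functions $\varphi^ke_j$, $k\ge0$, then form an orthonormal basis of $\mathcal H$.

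For $j\ge2$, (\ref{rep}) shows that $ze_j\in\mathcal H$. Also, $ze_1-\gamma e_1/\varphi=(z\varphi-\gamma)L\in\mathcal H$. Expanding these functions in the basis, we obtain
\begin{equation}\label{defM}
z\,e_j=\sum_iM_{ij}(\varphi)\,e_i,\qquad M(w)=\frac{\gamma\Pi}w+\widetilde M(w),
\end{equation}
with $\widetilde M$ holomorphic in $\D$.

Let $w\in\D\setminus\{0\}$ be a regular value of $\varphi$, and let $V(w)$ be the matrix $(e_j(z_l(w)))_{l,j}$. It is invertible. Indeed, if $F\in\mathcal N$ vanishes at all the $z_l(w)$, then $F=(\varphi-w)G$ with $G\in\mathcal H$, and $0=\langle F,\varphi G\rangle=\langle G,G\rangle-w\langle G,\varphi G\rangle$ forces $G=0$. Now (\ref{defM}) reads
\begin{equation}\label{diag}
M=V^{-1}\,{\rm diag}(z_1,\dots,z_m)\,V .
\end{equation}

The $e_j$ extend holomorphically across $\partial\Omega$, where $\varphi'\ne0$. We have $\langle\varphi^ke_j,e_i\rangle=\delta_{k0}\delta_{ij}$ for all $k\in\mathbb Z$. After the change of variable $w=\varphi(z)$, these numbers are Fourier coefficients, so that
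$$\sum_l\frac{e_j(z_l)\,\overline{e_i(z_l)}}{\gamma\,|\varphi'(z_l)|}=\delta_{ij}\qquad\text{for }|w|=1 .$$
On the circle, $V$ is thus a positive diagonal matrix times a unitary matrix. Hence (\ref{diag}) extends $M$ across the circle, and shows that $M$ is normal on it.
\end{proof}

\subsection{Schur's inequality implies the area theorem}

We keep the same assumption on $\Omega$, and write $M=\gamma f_*\Pi+A$. The function $A$ is holomorphic in $\D$, and $A'\in L^2(\D)$.

\begin{lemma}\label{defect}
We have $|\Omega^c|\le\pi\gamma^2$ and
\begin{equation}\label{gap}
\gamma^2\big(\M_*-\M(\Omega,\varphi)\big)\ge\int_\D(1-H^2)\,\|A'\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Schur's inequality, the function $Q=\|M\|^2-\sum_l|z_l|^2$ is nonnegative, and it vanishes where $M$ is normal. It is smooth and nonnegative on both sides of the unit circle, so that
\begin{equation}\label{Q}
Q=0\quad\text{and}\quad\nabla Q=0\qquad\text{on }\partial\D .
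\end{equation}
The flux of $\nabla\sum_l|z_l|^2$ through $\partial\D$ equals the flux of $\nabla|z|^2$ out of $\Omega$, which is $-4|\Omega^c|$. The flux of $\nabla\|M\|^2$ is $-4\pi\gamma^2+4\int_\D\|\widetilde M'\|^2$. Therefore
\begin{equation}\label{gron}
|\Omega^c|=\pi\gamma^2-\int_\D\|\widetilde M'\|^2 .
\end{equation}

In the sense of distributions in $\D\setminus\{0\}$,
$$\Delta Q=4\Big(\|M'\|^2-\sum_l|z_l'|^2\Big).$$
No mass appears at the critical values of $\varphi$, as one sees by pulling test functions back to $\Omega$. Near $0$, one branch $z_l$ has a simple pole of residue $\gamma$, and the others are bounded, with square integrable derivatives. Hence $Q=O(|w|^{-1})$, and $|w|^2\Delta Q$ is integrable.

For $t<1$, the function $U(w)=H(tw)^2$ is smooth on $\overline\D$, subharmonic, and $O(|w|^2)$. Green's formula with a cutoff near $0$, together with (\ref{Q}), gives $\int_\D U\Delta Q=\int_\D Q\Delta U\ge0$. Letting $t\to1$, we find $\int_\D H^2\Delta Q\ge0$, that is
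$$\int_{\{|\varphi|>\varepsilon\}}H(\varphi)^2=\int_{\varepsilon<|w|<1}H^2\sum_l|z_l'|^2\le\int_{\varepsilon<|w|<1}H^2\|M'\|^2+o(1)\qquad(\varepsilon\to0).$$
In the definition of $\M$, the set $\Omega\cap B_R$ may be replaced by $\{|\varphi|>\gamma/R\}$. With (\ref{gron}), we obtain
$$\gamma^2\M(\Omega,\varphi)\le\pi\gamma^2-\int_\D\|\widetilde M'\|^2+\lim_{\varepsilon\to0}\Big(\int_{\varepsilon<|w|<1}H^2\|M'\|^2-\frac{16\gamma^2}\pi\log\frac1\varepsilon\Big).$$
We substitute $M=\gamma f_*\Pi+A$. The terms without $A$ add up to $\gamma^2\M_*$, by the classical area formula $|K_*|=\pi-\int_\D|f_*'+w^{-2}|^2$. The terms linear in $A$ add up to
$$-2\gamma\re\int_\D\big((1-H^2)f_*'+w^{-2}\big)\,\overline{A_{11}'},$$
which is zero by Proposition \ref{lens}(ii). The quadratic terms give (\ref{gap}).
\end{proof}

For the case of equality, we need an estimate which does not depend on $m$.

\begin{lemma}\label{stab}
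Assume that $\Omega^c\subset B_{r_0}$, and let $\delta=\M_*-\M(\Omega,\varphi)$. There exists $c\in\C$, with $|c|\le C$, such that
$$\big|\varphi(z)\big(z-c-\gamma f_*(\varphi(z))\big)\big|\le C\sqrt\delta\qquad\text{for }|z|\ge3r_0 .$$
The constant $C$ depends only on $r_0$ and on a lower bound for $|\Omega^c|$.
\end{lemma}

\begin{proof}
By Lemma \ref{defect} and the Schwarz lemma, $\sqrt{|\Omega^c|/\pi}\le\gamma\le r_0$. Since $|H(w)|\le\frac4\pi\arctan|w|$, we have $1-H^2\ge\frac2\pi(1-|w|)$. Expanding $A$ in a power series, we deduce from (\ref{gap}) that
\begin{equation}\label{A}
\int_{\partial\D}\|A-A_0\|^2\le C\delta,\qquad\text{where }A_0=A(0).
\end{equation}

On $\partial\D$, the matrix $M$ is normal, so its operator norm is at most $r_0$. Hence the operator norms of $A$, of its mean $A_0$, and of $M_0=\gamma f_*\Pi+A_0$ are at most $C$. From $[M,M^*]=0$ and (\ref{A}), we get $\int_{\partial\D}\|[M_0,M_0^*]\|^2\le C\delta$. Now
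$$[M_0,M_0^*]=\gamma f_*[\Pi,A_0^*]+\gamma\overline{f_*}\,[A_0,\Pi]+[A_0,A_0^*],$$
and the functions $f_*,\overline{f_*},1$ are linearly independent in $L^2(\partial\D)$. Therefore $\|[A_0,\Pi]\|^2\le C\delta$, and in particular $\sum_{i\ge2}|(A_0)_{i1}|^2\le C\delta$.

Let $c=(A_0)_{11}$ and $\Theta=z-c-\gamma f_*(\varphi)$. By (\ref{defM}), $\Theta e_1=\sum_i(A_{i1}(\varphi)-c\,\delta_{i1})e_i$, and this function has norm at most $C\sqrt\delta$ in $\mathcal H$. As $\int_{\partial\Omega}|L|^2|dz|=2\pi\gamma$, it follows that $\int_{\partial\Omega}|\Theta\varphi L^2|\,|dz|\le C\sqrt\delta$. For $|z|\ge3r_0$, Cauchy's formula then gives $|\Theta\varphi L^2|\le C\sqrt\delta$ and $|L^2-1|\le\gamma/(2r_0)\le1/2$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{area}.} We exhaust $\Omega$ by an increasing sequence of exterior domains $\Omega_j$ with analytic boundaries, all containing $\{|z|\ge r_0\}$. Along a subsequence, their Ahlfors functions $\varphi_j$ converge locally uniformly in $\Omega\cup\{\infty\}$. The limit $\varphi$ is admissible, since $\pi\gamma_j^2\ge|\Omega^c|>0$.

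We have $\M(\Omega_j,\varphi_j)\to\M(\Omega,\varphi)$. Indeed, dominated convergence applies on a fixed disk, and near infinity $H(\varphi_j)^2=16\gamma_j^2y^2/(\pi^2r^4)+O(r^{-3})$ uniformly in $j$. Thus $\M(\Omega,\varphi)\le\M_*$.

If equality holds, Lemma \ref{stab} gives, in the limit, $z=c+\gamma f_*(\varphi(z))$ near infinity. By analytic continuation this holds in all of $\Omega$. Hence $\Omega\subset c+\gamma\Omega_*$. \qed

\section{Bodies of revolution}\label{s4}

We prove Theorem \ref{space}. There is no conformal map here, but the test vorticity solves a second order problem, to which the maximum principle applies.

\smallskip
\textbf{Preliminary remark.} We use the classical passage to five dimensions, see \cite{PP}. Let $K$ be a body of revolution. Averaging over the rotations and reflections which fix the axis, we may restrict the infimum $\mathcal D(K)$ to the fields
$$v=\curl\Big(\frac u2\,(-x_2,x_1,0)\Big),\qquad u=u(r,t).$$
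We regard $u$ as a function in $C_c^\infty(\R^5)$, where $\R^5=\{(x',t);\ x'\in\R^4\}$ and $r=|x'|$. Let $\widetilde K\subset\R^5$ be the set with the same section as $K$. Then
$$|\curl v|=\frac r2|\Delta u|,\qquad 4\pi\int_{\R^3}|\nabla v|^2=\int_{\R^5}|\Delta u|^2,\qquad\pi|K|=\int_{\widetilde K}g^2,\quad\text{where }g=\frac1r .$$
The condition on $v$ means that $r^2(u-1)$ is locally constant near $K$. By our connectedness assumption, it amounts to $u=1$ near $\widetilde K$.

The function $g$ is superharmonic in $\R^5$. Let $\Gamma$ be the fundamental solution of $-\Delta$. Let $\W$ be the convex set of the potentials $W=\Gamma*\mu\le g$, with $\mu\ge0$ of finite mass $a(W)$. We define
$$S=\sup\big\{\|W\|_{L^2}^2\,a(W)^{-3/2};\ W\in\W,\ W\ne0\big\}.$$
The quotient is invariant under the scaling $W\mapsto\lambda W(\lambda\,\cdot)$, which preserves $\W$. For a compact set $F$, the regularized reduced function $W_F$ of $g$ on $F$ belongs to $\W$. It equals $g$ a.e. on $F$, and its measure is carried by $F$, see \cite[Ch.~5]{AG}.

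\smallskip
\textbf{Step 1: $S$ is finite and attained.} Averaging $W\le g$ over a ball gives $\mu(B_R(x))\le CR^2$. Moreover $\|W\|_{L^2}^2=c_0\iint|x-y|^{-1}d\mu\,d\mu$. For $a(W)=1$, the part $\{|x-y|<R\}$ of this integral is at most $CR$, and the other part is at most $c_0/R$. Thus $S<\infty$.

Let $(\mu_j)$ be a maximizing sequence of mass $1$. By the same two bounds, there are balls of a fixed radius whose masses stay away from $0$. They remain at bounded distance from the axis, since $W_j\le g$. After translations along the axis, a subsequence converges vaguely to a measure $\mu$ of mass $a\in(0,1]$, with $W=\Gamma*\mu\in\W$. We split $\mu_j$ along balls whose radii tend slowly to infinity. The two bounds give
$$S\le\|W\|_{L^2}^2+S(1-a)^{3/2}\le S\big(a^{3/2}+(1-a)^{3/2}\big).$$
So $a=1$ and $\|W\|_{L^2}^2=S$. From now on, maximizers have mass $1$.

\smallskip
\textbf{Step 2: a lower bound.} Let $|K|>0$, let $u=1$ near $\widetilde K$, and let $a=a(W_{\widetilde K})$. Then $a=-\int W_{\widetilde K}\,\Delta u$, and $\Delta u=0$ on $\widetilde K$. By the Cauchy--Schwarz inequality,
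$$a^2\le\|\Delta u\|_{L^2}^2\,\big(Sa^{3/2}-\pi|K|\big).$$
Optimizing in $a$, we find
\begin{equation}\label{low}
4\pi\mathcal D(K)\ge\frac4{3S}\Big(\frac{4\pi|K|}S\Big)^{1/3}.
\end{equation}

\textbf{Step 3: a symmetric maximizer.} Let $T$ be a half space $\{x'\cdot e<b\}$ or $\{\pm t<b\}$, with $b\ge0$, and let $\theta$ be the reflection in $\partial T$. Note that $g\ge g\circ\theta$ in $T$. If $W=\Gamma*\mu$ is a maximizer, we have in $T$
$$W=p_0+p_1,\qquad W\circ\theta=p_0+p_2 .$$
Here $p_1,p_2$ are the Green potentials in $T$ of the restrictions of $\mu$ and of its reflection, and $p_0$ is the harmonic potential of $\mu$ folded onto the complement of $T$.

Let $q$ be the least superharmonic majorant of $p_1$ and $p_2$. By Mokobodzki's lemma (see the Appendix), $q$ and $p_1+p_2-q$ are the Green potentials of two positive measures. We keep the first one in $T$, reflect the second one, and add $\mu_{|\partial T}$. The resulting measure has mass $1$ and the same folding as $\mu$. Its potential $\widehat W$ therefore satisfies, in $T$,
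$$\widehat W=p_0+q,\qquad\widehat W\circ\theta=p_0+p_1+p_2-q .$$
Since $g-p_0$ is a superharmonic majorant of $p_1$ and $p_2$, we have $\widehat W\le g$ in $T$. Also $\widehat W\circ\theta\le W\circ\theta\le g\circ\theta$. Hence $\widehat W\in\W$.

The pair $(\widehat W,\widehat W\circ\theta)$ has the same sum as $(W,W\circ\theta)$, and $\widehat W\ge\max(W,W\circ\theta)$ in $T$. As $W$ is a maximizer, this inequality is an equality a.e. So the polarization of $W$ is a maximizer.

The set of maximizers is closed in $L^2$. The symmetrizations in $x'$ and in $t$ are $L^2$-limits of iterated polarizations of this kind \cite{BS}. We may thus choose a maximizer $W=\Gamma*\mu$ which is a nonincreasing function of $r$ and of $|t|$.

\smallskip
\textbf{Step 4: the maximizer produces a flow with no slip.} Put $\lambda=3S/4$. Differentiating along segments of $\W$, we get
\begin{equation}\label{el}
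\int WW'-\lambda\,a(W')\le S-\lambda\qquad\text{for all }W'\in\W .
\end{equation}
By Step 1, $U=\Gamma*W$ is continuous and tends to $0$ at infinity, and $U\in H^2_{loc}$. Let $s$ be the least superharmonic majorant of $(U-\lambda)_+$, and let $u=U-s$. By the theory of the obstacle problem \cite[Ch.~IV]{KS}, $u$ is continuous and tends to $0$ at infinity, and
$$u\le\lambda,\qquad u=\Gamma*(W\chi_{F^c}),\qquad\text{where }F=\{u=\lambda\}\text{ is compact.}$$
For $W'=\Gamma*\mu'$, the left side of (\ref{el}) is therefore $\int_FWW'-\int(\lambda-u)\,d\mu'$. We use (\ref{el}) for $W'=W_F$, and the fact that it is an equality for $W'=W$:
$$\int_FWg\le S-\lambda=\int_FW^2-\int(\lambda-u)\,d\mu .$$
Since $0<W\le g$, this gives
\begin{equation}\label{val}
W=g\ \text{ a.e. on }F,\qquad\int_Fg^2=\frac S4,\qquad\int|\Delta u|^2=\int_{F^c}W^2=\lambda .
\end{equation}

Let $T$ be as in Step 3. On the open set $T\cap\{u<u\circ\theta\}$ we have $-\Delta u=W\ge W\circ\theta\ge-\Delta(u\circ\theta)$. By the maximum principle, this set is empty. Hence $u$ is a nonincreasing function of $r$ and of $|t|$.

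Let $K\subset\R^3$ be the body for which $\widetilde K$ is the closure of the interior of $F$. It has the form announced in the theorem, $\widetilde K=F$ a.e., and $bF$ is a neighborhood of $\widetilde K$ for every $b>1$. After dilation, truncation at infinity and mollification, $u/\lambda$ is a competitor for $K$. By (\ref{val}), $4\pi\mathcal D(K)\le1/\lambda=4/(3S)$ and $\pi|K|=S/4$. So equality holds in (\ref{low}). Thus $K$ and its dilates are optimal, and $u/\lambda$ defines the flow around $K$.

In the fluid, the vorticity has modulus $rW/(2\lambda)\le1/(2\lambda)$. At a boundary point $x$ with $r\ne0$ and $t\ne0$, the set $F$ has positive lower density, by monotonicity. Since $W$ is superharmonic and equals $g$ a.e. on $F$, we have $W(x)=g(x)$. Lower semicontinuity and $W\le g$ then show that $rW\to1$ at $x$. \qed

\section{Appendix}

\noindent{\bf Some facts of function theory and potential theory}

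\smallskip
Let $\Omega$ be an exterior domain bounded by finitely many disjoint analytic Jordan curves, oriented counterclockwise. There exist functions $\varphi$ and $L$, holomorphic near $\overline\Omega\cup\{\infty\}$, such that $\varphi$ is admissible and
\begin{equation}\label{gar}
L(\infty)=1,\qquad|\varphi|=1\ \text{ and }\ \frac1i\,\varphi L^2\,dz=|L|^2\,|dz|\ \text{ on }\partial\Omega .
\end{equation}
They are the Ahlfors function and a square root of the Garabedian function, see \cite[Ch.~I, \S4]{Ga}. The map $\varphi:\Omega\cup\{\infty\}\to\D$ is a finite branched covering, with $\varphi'\ne0$ on $\partial\Omega$. The space $\mathcal N$ of Lemma \ref{model} is spanned by Szeg\H o kernels, and their derivatives, at the zeros of $\varphi$. These functions extend holomorphically across $\partial\Omega$, see \cite{Be}.

Mokobodzki's lemma \cite[\S2.1]{BBC} says the following. If $s_1,s_2$ are nonnegative superharmonic functions in a half space, and $q$ is the least nonnegative superharmonic function with $q+s_2\ge s_1$, then $s_1=q+q'$ with $q'$ nonnegative and superharmonic. We used it with $s_1=p_1+p_2$ and $s_2=\min(p_1,p_2)$.

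\medskip
\noindent{\bf The flow around a measurable set}

\smallskip
Consider the functions $\eta\in H^2_{loc}(\R^2)$ with $D^2\eta\in L^2$ and $\nabla\eta=0$ a.e. on $E$, modulo constants. Since $|E|>0$, they form a Hilbert space for the norm $\|D^2\eta\|_{L^2}$. Let $\psi_0$ be smooth, odd in $y$, zero on a disk containing $E$, and equal to $y\log r$ near infinity. Then $\Delta^2\psi_0$ has compact support and mean zero. So there is $\eta_E$ in this space with $\int D^2\eta_E:D^2\eta=-\int\eta\,\Delta^2\psi_0$ for all $\eta$, and $\psi_E=\psi_0+\eta_E$ satisfies (\ref{stokes}).

Near infinity, $\eta_E$ is biharmonic with $D^2\eta_E\in L^2$. Its Fourier series gives (\ref{exp}) and $\Delta\psi_E=2y/r^2+O(r^{-2})$. By Lemma \ref{pair}(a), two solutions have the same Laplacian, so they differ by a constant. In particular $\rho(c+\gamma E)=\gamma\rho(E)$.

\medskip
\noindent{\bf A proof of Proposition \ref{lens}}

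\smallskip
The profile is due to Richardson \cite{Ri}. We derive it again in the form that we need. The map $s=\frac4\pi\artanh w$ sends $\D$ onto the strip $\Sigma=\{s=p+iq;\ |q|<1\}$, and $q=H(w)$. We put
$$\alpha(\tau)=\frac{n(2\tau)}{d(2\tau)},\qquad\beta(\tau)=(2+\alpha(\tau))(1+2\tau)e^{-2\tau},$$
$$Z(s)=\frac4\pi\Big(\frac1s+\int_0^\infty\alpha\sin\tau s\,d\tau\Big),\qquad X(s)=\frac4\pi\Big(-\frac1s+\int_0^\infty\beta\sin\tau s\,d\tau\Big).$$
Both $\alpha$ and $\beta$ equal $3/(4\tau)+O(1)$ near $0$, and are $O(\tau e^{-2\tau})$ at infinity. Hence $Z$ and $X$ are meromorphic for $|q|<2$. By the Riemann--Lebesgue lemma,
\begin{equation}\label{ends}
Z\to\pm\tfrac32,\quad X\to\pm\tfrac32,\quad Z'\to0\qquad\text{as }p\to\pm\infty,\text{ uniformly for }|q|\le1 .
\end{equation}
On the line $q=1$, we write $1/s=-i\int_0^\infty e^{i\tau s}d\tau$ and compare the coefficients of $e^{\pm i\tau p}$. The definition of $\beta$ and the identity $\alpha(1-2\tau)e^{2\tau}=\beta-2$ give
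\begin{equation}\label{bc}
Z-2iqZ'=\overline X\qquad\text{for }q=\pm1,
\end{equation}
the case $q=-1$ following by conjugation.

\smallskip
{\em Proof of (i).} From $e^{-\tau}+\alpha\cosh\tau=2\tau\sinh\tau/d(2\tau)$ and $e^{-\tau}-\alpha\sinh\tau=2d(\tau)/d(2\tau)$, we get
$$Z(p\pm i)=x_*(p)\mp iy_*(p).$$
Let $t_k\in(k\pi,(k+\frac12)\pi)$, $k\ge1$, be the positive roots of $\tan t=t$. Then $d(t)=\frac{t^3}3\prod_k(1+t^2/t_k^2)$, and
$$\frac{\tau^2\sinh\tau}{d(2\tau)}=\frac38\prod_k\frac{1+\tau^2/(k\pi)^2}{1+4\tau^2/t_k^2},\qquad
\frac{d(\tau)}{d(2\tau)}=\frac18\prod_k\frac{1+\tau^2/t_k^2}{1+4\tau^2/t_k^2}.$$
Each factor has the form $b+(1-b)/(1+4\tau^2/t_k^2)$ with $0<b<1$. It is the Fourier transform of a probability measure whose absolutely continuous part is positive everywhere. Hence $x_*'>0$ and $y_*>0$.

So $Z$ maps $\partial\Sigma$, completed by its two ends, onto a Jordan curve described once clockwise. It has a single simple pole in $\Sigma$. By the argument principle, $f_*(w)=Z(\frac4\pi\artanh w)=1/w+O(w)$ maps $\D$ conformally onto $\Omega_*\cup\{\infty\}$. Plancherel's formula, with $t=2\tau$, gives
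$$|K_*|=2\int_\R y_*x_*'=\frac4\pi\int_0^\infty\frac{t^2(t\sinh t-2\cosh t+2)}{d(t)^2}\,dt
=\frac4\pi\Big[\frac{2t\sinh t-2\cosh t+2-t^2}{d(t)}\Big]_0^\infty=\frac8\pi .$$
The residues at $\tau=it_1/2$ show that $-y_*'/x_*'\to\tan(\pi-t_1/2)$ as $p\to+\infty$. The two corners thus have the opening $2\pi-t_1\approx102.5^\circ$.

\smallskip
{\em Proof of (ii).} The form $2q\,d\overline Z-i(\overline Z-X)\,ds$ is closed in $\overline\Sigma\setminus\{0\}$. It vanishes along $\partial\Sigma$ by (\ref{bc}), and its coefficients tend to $0$ at both ends by (\ref{ends}). Its integral over each vertical section with $p\ne0$ is therefore zero. Hence it has a single-valued primitive $P$, which vanishes on $\partial\Sigma$ and at the ends:
\begin{equation}\label{P}
dP=2q\,d\overline Z-i(\overline Z-X)\,ds .
\end{equation}
By (\ref{P}), the form $(1-q^2)\,d\overline Z+\frac i2P\,ds$ is closed too, and the same argument gives a primitive $\Psi$ which vanishes on $\partial\Sigma$ and at the ends. Near $s=0$, we have $P=O(\log|s|)$ and $\Psi=\overline Z+O(1)$.

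In the variable $w$, the function $\Psi$ is continuous up to $\partial\D$, where it is zero, and
$$\partial_{\bar w}\Psi=(1-H^2)\overline{f_*'},\qquad\Psi=1/\bar w+O(1)\ \text{ near }0 .$$
For a polynomial $G$, Stokes' formula gives
$$\int_{\varepsilon<|w|<1}(1-H^2)\overline{f_*'}\,G=-\frac1{2i}\oint_{|w|=\varepsilon}\Psi\,G\,dw=O(\varepsilon),
\qquad\text{while}\quad\int_{\varepsilon<|w|<1}\bar w^{-2}G=0 .$$
The function in (ii) is bounded near $0$, and square integrable because $f_*$ is univalent. We conclude by the density of polynomials.

\smallskip
{\em Proof of (iii).} We view $P$ as a function of $z=Z(s)\in\Omega_*$, and extend it by $0$ to $K_*$. It is continuous, and (\ref{P}) gives $\partial_{\bar z}P=2H(\varphi_*)\chi_{\Omega_*}$ in the sense of distributions in $\C$, the two corners being removable. Since the right side is real and bounded, $P\in H^1_{loc}$ and there is a real function $\psi_*$ with $2\partial_z\psi_*=-\frac\pi8P$. It satisfies $\Delta\psi_*=h_{\varphi_*}$ and $\nabla\psi_*=O(\log r)$, so it has an expansion (\ref{exp}).

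To find $\rho$, we integrate (\ref{P}) along the real half line $s=p>0$. Since $\alpha-\beta=\alpha\,n(2\tau)-2(1+2\tau)e^{-2\tau}$, we get
$$\partial_y\psi_*=\frac\pi8\int_p^\infty(Z-X)=\frac12\log\Big(1+\frac4{p^2}\Big)-\frac4{4+p^2}+\frac12\int_0^\infty\frac{\alpha(\tau)\,n(2\tau)}\tau\cos\tau p\,d\tau .$$
As $p\to0$, we have $x=Z(p)\sim4/(\pi p)$, so that $\partial_y\psi_*=\log(\pi x/2)-1+J/2+o(1)$. By (\ref{exp}), this equals $\log(x/\rho)-1/2+o(1)$. Hence $\rho=\frac2\pi e^{(1-J)/2}$. \qed

\end{document}
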